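\documentclass[oneside,english]{amsart}
\usepackage{amsthm,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title{Bounded Fisher Information Gives Sine Statistics for Almost Every Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a bound on the Fisher information of a convergent tuple of random Hermitian matrices gives sine-kernel eigenvalue statistics for almost every self-adjoint polynomial in the tuple. No independence, invariance or formula for the density is assumed. Exceptional polynomials do occur, but along a subsequence the non-composite ones lie in countably many isospectral classes. The proof rests on a regularity theorem for variables of finite free Fisher information: left and right multiplication by two polynomials have an absolutely continuous joint spectral measure, apart from algebraic exceptions.
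\end{abstract}
\maketitle

\section{Introduction.}

Shlyakhtenko and Skoufranis \cite{SS} proved that a non-constant self-adjoint polynomial in free non-atomic variables has no atoms. Charlesworth and Shlyakhtenko \cite{CS} and Mai, Speicher and Weber \cite{MSW} found that freeness can be replaced by regularity of the joint law, for instance by finiteness of Voiculescu's free Fisher information $\Phi^*$ \cite{Voi}. Banna and Mai \cite{BM} then obtained H\"older continuity of the distribution function. As pointed out in \cite{CS}, such results are a macroscopic form of eigenvalue repulsion for polynomials in random matrices. We ask whether regularity alone also determines the repulsion between neighbouring eigenvalues.

Microscopic results are available for specific ensembles. Figalli and Guionnet \cite{FG} treated weakly coupled matrix models and polynomials close to the identity. For polynomials in Wigner matrices, Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved local laws, and Guionnet, Huang and Wang \cite{GHW} have just proved bulk universality for non-composite polynomials at all but finitely many energies. These proofs use a transport map or a closed equation for the resolvent. Neither is available under a regularity assumption.

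Let $Y^N=(Y_1,\dots,Y_n)$ be random Hermitian $N\times N$ matrices, and let $y=(y_1,\dots,y_n)$ be self-adjoint elements of a tracial von Neumann algebra. We write $Y^N\to y$ if the normalized traces $\tr q(Y^N)$ converge in probability to $\tau(q(y))$ for all polynomials $q$, and if $\max_j\|Y_j\|$ is at most a fixed constant with probability tending to one. If $p_N$ is the joint density, put
\[
I(Y^N)=\frac4{N^3}\int|\nabla\sqrt{p_N}|^2 ,
\]
where the Euclidean norm is $(\sum_j\Tr Y_j^2)^{1/2}$. For independent GUE matrices $I=n$.

A non-constant polynomial is \emph{composite} if it equals $f(Q)$, where $Q$ is a polynomial and $f$ is a polynomial in one variable of degree at least two. Two self-adjoint polynomials are in the same \emph{isospectral class}, written $P\sim Q$, if there are real numbers $c\ne0$ and $b$ such that $P(A)$ and $cQ(A)+b$ have the same characteristic polynomial for every tuple of matrices $A$. In our setting the law $\mu$ of $P(y)$ will have a density $\rho$. Let $\lambda_i$ be the eigenvalues of $P(Y^N)$, and let $\omega_{\sin}$ be the determinantal process with kernel $\sin\pi(x-x')/\pi(x-x')$. We say that $P$ \emph{has sine statistics} if
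\begin{equation}\label{eq:sine}
\int\Big|\E\Psi\Big(\sum_i\delta_{N\rho(t)(\lambda_i-t)}\Big)-\E\Psi(\omega_{\sin})\Big|\,d\mu(t)\longrightarrow0
\end{equation}
for every bounded, vaguely continuous function $\Psi$ of a point configuration.

\begin{thm*}
Suppose that $Y^N\to y$ and $\sup_NI(Y^N)<\infty$. Then every subsequence has a further subsequence along which all non-composite self-adjoint polynomials, outside countably many isospectral classes, have sine statistics. If $I(Y^N)\to\Phi^*(y)$, there are no exceptional classes and no subsequence is needed.
\end{thm*}

\begin{cor*}
Suppose that $Y^N\to y$, $\sup_NI(Y^N)<\infty$ and $n\ge2$. Choose $P$ at random from any absolutely continuous law on the self-adjoint polynomials of degree at most $d$, where $d\ge1$. Then the left side of \eqref{eq:sine} tends to zero in probability.
\end{cor*}

The bound on $I$ only asks that the conditional law of a matrix entry, given all the others, have Fisher information $O(N)$ on average. It holds in the following situations:
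\begin{enumerate}
\item The real coordinates are independent and each has Fisher information $O(N)$. Their laws, means and variances may all differ.
\item $Y^N$ is obtained from ensembles satisfying the bound by mixing, or by adding an arbitrary independent tuple.
\item $p_N=e^{-NW_N}$ and $\E|\nabla W_N|^2=O(N)$. No second derivatives are involved, and $W_N$ may oscillate on the scale of the eigenvalue spacing.
\end{enumerate}
In the special case of a fixed polynomial potential with bounded moments, one has $I(Y^N)\to\Phi^*(y)$. In general the exceptions cannot be removed: Section \ref{sec:proof} gives an example in which $Y_1$ has symplectic statistics. The theorem says that such defects are confined to few polynomials. For example, along a subsequence they can affect $Y_1+\theta Y_2$ for only countably many $\theta$. Note that \eqref{eq:sine} is a fixed-energy statement outside a set of energies of vanishing measure. For Wigner matrices our conclusion is therefore weaker than that of \cite{GHW}.

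In Section \ref{sec:joint} we prove the regularity theorem which takes the place of a local law.

\begin{thm*}
Suppose that $\Phi^*(y)<\infty$, let $M=W^*(y)$, and let $P,Q$ be self-adjoint and non-composite. If $P\not\sim Q$, then left multiplication by $P(y)$ and right multiplication by $Q(y)$ on $L^2(M)$ have an absolutely continuous joint spectral measure on $\R^2$. If $P=Q$, the same holds on $L^2(M)\ominus L^2(W^*(P(y)))$.
\end{thm*}

Section \ref{sec:sine} identifies the sine process from its loop equations. In Section \ref{sec:local} we show that the error in the loop equations for $P$ is a projection of a single vector, the difference between the classical and free scores. We then show that non-isospectral polynomials give orthogonal projections, so that Bessel's inequality finishes the proof.

The use of microscopic loop equations to prove universality is due to Bourgade and Huang \cite{BH}. Their derivation from quantum ergodicity, and the role of non-composite polynomials, appear in \cite{GHW}. We need a characterization without a priori moment bounds, and we deduce it from a theorem of Kuijlaars and Mi\~na-D\'iaz \cite{KM} by way of the DLR equations (see \cite{DHLM,Ass}). Microscopic limits of Cauchy transforms were studied by Aizenman and Warzel \cite{AW}.

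\section{Joint Spectral Measures and Commutants.}\label{sec:joint}

\subsection{Notation and the conjugate relation.}

Let $\F$ be the free $*$-algebra on self-adjoint generators $X_1,\dots,X_n$, with free difference quotients $\partial_j$. We write $\partial_jx=\sum x_{(1)}\otimes x_{(2)}$. In this section $\Phi^*(y)<\infty$. That is, there are $\xi_j\in L^2(M)$ with $\tau(\xi_jx)=(\tau\otimes\tau)(\partial_jx)$ for all polynomials $x$, and $\Phi^*(y)=\sum\|\xi_j\|_2^2$. We use the following known results.
\begin{enumerate}
\item[(a)] A nonzero polynomial in $y$ has no kernel \cite[Theorem 3]{CS}. We thus view $\F$ as a subalgebra of $M$.
\item[(b)] If a $2\times2$ matrix over $\F$ has a kernel when evaluated at $y$, then it is the product of a column and a row over $\F$ \cite[Theorem 1.1]{MSY}.
\item[(c)] If $P$ is non-composite, then $P-z$ is irreducible for all but finitely many $z\in\C$ \cite{Vol}.
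\item[(d)] Two principal left ideals of $\F$ with nonzero intersection have principal sum and intersection. If $a,b\neq0$ and $\F/\F a\cong\F/\F b$, then $a\oplus1=A(b\oplus1)B$ for some $A,B\in GL_2(\F)$ \cite[Sections 0.5 and 2.3]{Coh}.
\item[(e)] Let $G_\nu(z)=\int(z-t)^{-1}d\nu(t)$. If $\nu$ is finite and positive and $f\in L^1(\nu)$, then $|G_\nu(z)|\to\infty$ and $G_{f\nu}(z)/G_\nu(z)\to f(t)$ as $z\to t\pm i0$, for almost every $t$ with respect to the singular part of $\nu$ (Poltoratski's theorem; see \cite{JL}).
\end{enumerate}

Fix a self-adjoint $P$ of degree $d\ge1$. Let $\cS\subset\F$ be the smallest subspace with $\partial_jP\in\cS\otimes\F$ for all $j$. Its elements have degree less than $d$, and a monomial of top degree shows that $1\in\cS$. Choose a basis $f_1=1,f_2,\dots,f_D$. Self-adjointness and minimality give
\[
\partial_jP=\sum_{\alpha,\beta}a^j_{\alpha\beta}\,f_\alpha\otimes f_\beta^*,
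\]
where the matrices $a^j$ are Hermitian and have no common kernel. Their ranges therefore span $\C^D$.

Let $\mu$ be the law of $P$, let $E_P$ be the conditional expectation onto $W^*(P)$, and let $R(z)=(z-P)^{-1}$. For $x\in L^2(M)$ put
\[
m_z(x)=\tau(R(z)x),\qquad m_t^\pm(x)=m_{t\pm i0}(x),\qquad\phi_t(x)=E_P(x)(t).
\]
On the space $\mathcal L=\F+\sum_j\F\xi_j\F$, which has countable dimension, $m_t^\pm$ and $\phi_t$ can be chosen linear outside a single null set. For $\mu$-almost every $t$, the functional $\phi_t$ is a state on $\F$ and vanishes on $(P-t)\F$.

The conjugate relation extends to products $T$ of polynomials and resolvents, with $\partial_jR=R\,\partial_jP\,R$. This follows by expanding at infinity and continuing analytically. Applying it to $uTv$, where $u,v\in\F$, gives
\begin{equation}\label{eq:conj}
\tau(T\,\Theta_j(u,v))=(\tau\otimes\tau)(u\,\partial_jT\,v),
\end{equation}
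where $\Theta_j(u,v)=v\xi_ju-v(\tau\otimes1)(\partial_ju)-(1\otimes\tau)(\partial_jv)u\in\mathcal L$.

\subsection{Boundary values.}

\begin{lem}\label{lem:ac}
The measure $\mu$ has a density $\rho$. In particular, $m_t^+-m_t^-=-2\pi i\rho(t)\phi_t$ almost everywhere.
\end{lem}
\begin{proof}
Take $T=R(z)$ in \eqref{eq:conj} and divide by $m_z(1)^2$. By (e), for almost every $t$ with respect to the singular part of $\mu$,
\begin{equation}\label{eq:crit}
\sum a^j_{\alpha\beta}\,\phi_t(f_\alpha u)\phi_t(vf_\beta^*)=0\qquad(u,v\in\F,\ 1\le j\le n).
\end{equation}
Let $\Omega$ be the cyclic vector in the GNS space of $\phi_t$. Compress the generators to the span of the vectors $q\Omega$ with $\deg q\le d$. We get Hermitian matrices $A_j$, of size bounded in terms of $n$ and $d$, with $q(A)\Omega=q\Omega$ whenever $\deg q\le d$. In particular $P(A)\Omega=t\Omega$. Equation \eqref{eq:crit} says that $\sum a^j_{\alpha\beta}\langle Bf_\beta^*\Omega,f_\alpha^*\Omega\rangle=0$ for every rank one $B$, and hence for every $B$. So $t$ is a critical value of the function $(A,\Omega)\mapsto\langle P(A)\Omega,\Omega\rangle$ on Hermitian tuples and unit vectors. By the semialgebraic Sard theorem there are finitely many such values. By (a), $\mu$ has no atoms, so its singular part vanishes.
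\end{proof}

From now on $P$ is non-composite.

\begin{lem}\label{lem:privalov}
For almost every $t$, there are no nonzero $f,g\in\cS$ and $p\in\F$ with $\deg p<d$ such that $m_t^+(fug^*)=\tau(up)$ for all $u\in\F$.
\end{lem}
\begin{proof}
The pairs $(f\otimes g^*,p)$, where $f$ and $g$ may be zero, form the cone over a projective variety $\mathcal C$. Consider the linear forms $L_u(z)=m_z(fug^*)-\tau(up)$. Choose $z_0$ in the upper half-plane with $P-z_0$ irreducible. A common zero of all $L_u(z_0)$ satisfies $g^*R(z_0)f=p$. If $f\otimes g^*=0$, this forces $p=0$. Otherwise (b) gives a factorization
\[
\begin{pmatrix}z_0-P&f\\ g^*&p\end{pmatrix}=\begin{pmatrix}q_1\\ q_2\end{pmatrix}\begin{pmatrix}q_3&q_4\end{pmatrix}.
\]
Then $z_0-P=q_1q_3$ with $\deg q_1\le\deg f<d$ and $\deg q_3\le\deg g<d$, which is impossible.

Hence there are $u_1,\dots,u_k$ whose forms have no common zero on $\mathcal C$ at $z_0$. By elimination theory, the $k$-tuples of forms which do have a common zero form a Zariski closed set. Choose a polynomial $\mathcal R$ which vanishes on this set but not at $(L_{u_i}(z_0))_i$. The analytic function $z\mapsto\mathcal R((L_{u_i}(z))_i)$ is not identically zero. By the Luzin--Privalov theorem its nontangential boundary values are nonzero almost everywhere.
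\end{proof}

\begin{lem}\label{lem:ann}
For $\mu$-almost every $t$ the following holds: if $x\in\F$ and $\phi_t(ux)=0$ for all $u\in\F$, then $x\in\F(P-t)$. In particular, the functionals $\phi_t(f_\alpha\,\cdot\,)$ are linearly independent, and the matrix $W(t)_{\beta\alpha}=\phi_t(f_\alpha f_\beta^*)$ is positive definite.
\end{lem}
\begin{proof}
The Cauchy--Schwarz inequality for $E_P$ extends the hypothesis to all $u\in\mathcal L$. With $T=xR(z)$, equation \eqref{eq:conj} reads
\[
m_z(\Theta_j(u,v)x)=\sum\tau(ux_{(1)})m_z(vx_{(2)})+\sum a^j_{\alpha\beta}\,m_z(f_\alpha ux)m_z(vf_\beta^*).
\]
Subtract the two boundary values at $t$. Since $m_t^+$ and $m_t^-$ agree on $\mathcal Lx$, we obtain
\begin{equation}\label{eq:ann}
m_t^+(fux)=\tau(up)\quad(u\in\F),\qquad\text{where}\quad f=\sum a^j_{\alpha\beta}\phi_t(vf_\beta^*)f_\alpha,\quad p=-\sum\phi_t(vx_{(2)})x_{(1)}.
\end{equation}
For $v=1$ and a suitable $j$ we have $f\ne0$. By Lemma \ref{lem:privalov}, $x$ cannot be a nonzero element of $\cS^*$. Thus the functionals $\phi_t(\,\cdot\,f_\beta^*)$ are linearly independent, and the polynomials $f$ in \eqref{eq:ann} span $\cS$ as $v$ and $j$ vary. Taking a linear combination, we find $p\in\F$ with $m_t^+(ux)=\tau(up)$ for all $u$. Replacing $u$ by $(t-P)u$ gives $\tau(ux)=\tau(up(t-P))$, so $x=p(t-P)$.
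\end{proof}

\subsection{Absolute continuity in the plane.}

\begin{thm}\label{thm:joint}
Let $P,Q$ be self-adjoint and non-composite. The joint spectral measure of left multiplication by $P$ and right multiplication by $Q$ is absolutely continuous on $L^2(M)$ if $P\not\sim Q$, and on $L^2(M)\ominus L^2(W^*(P))$ if $P=Q$.
\end{thm}
\begin{proof}
We mark objects associated with $Q$ by a prime. Fix $x\in\F$. For $c\in\mathcal L$ consider the measure
\[
\nu^c(dt,ds)=\tau(e(dt)\,x\,e'(ds)\,c),
\]
where $e,e'$ are the spectral measures of $P,Q$. Then $\nu=\nu^{x^*}$ is the joint spectral measure of the vector $x$. Its marginals are absolutely continuous with respect to $\mu$ and $\mu'$. Write $\nu=\int\nu_s\,ds$ and $d\nu^c=\chi_{t,s}(c)\,d\nu$. For $\nu$-almost every $(t,s)$, the functional $\chi=\chi_{t,s}$ satisfies
\begin{equation}\label{eq:chi}
\chi(x^*)=1,\qquad\chi((Q-s)u)=0,\qquad\chi(u(P-t))=0\qquad(u\in\F).
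\end{equation}

With $T=R(z)xR'(z')$, equation \eqref{eq:conj} reads
\begin{align*}
\tau(T\Theta_j(u,v))={}&\sum a^j_{\alpha\beta}\,m_z(f_\alpha u)\tau(Tvf_\beta^*)+\sum m_z(x_{(1)}u)m'_{z'}(vx_{(2)})\\
&+\sum a'^j_{\alpha\beta}\,\tau(Tf'_\alpha u)m'_{z'}(vf_\beta'^*).
\end{align*}
As a function of $z'$, $\tau(Tc)$ is the Cauchy transform of the density
\[
s\mapsto\Gamma_s(z,c)=\int\frac{\chi_{t,s}(c)}{z-t}\,d\nu_s(t).
\]
For almost every $s$ we may let $z'\to s\pm i0$, simultaneously for all $u,v$ and all $z$ in a countable dense set. Fix such an $s$, and suppose that
\begin{equation}\label{eq:v}
m_s'^+(vg)=m_s'^-(vg)=0\qquad\text{for all }g\in\cS'^*.
\end{equation}
Then the last sum vanishes in both limits, and subtraction gives
\[
\Gamma_s(z,\Theta_j(u,v))=\sum a^j_{\alpha\beta}\,m_z(f_\alpha u)\Gamma_s(z,vf_\beta^*)+\rho'(s)\sum m_z(x_{(1)}u)\phi'_s(vx_{(2)}).
\]
By continuity this holds for all non-real $z$.

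Now let $(t,s)$ be a typical point of the singular part of $\nu$. Then $t$ is typical for the singular part of $\nu_s$. Also $t$ and $s$ are typical for $\mu$ and $\mu'$, so that $m_t^\pm$ exist, $\rho(t)\rho'(s)>0$, Lemma \ref{lem:ann} applies, and $P-t$, $Q-s$ are irreducible. Divide by $G_{\nu_s}(z)$ and let $z\to t\pm i0$. By (e),
\[
\chi(\Theta_j(u,v))=\sum a^j_{\alpha\beta}\,m_t^\pm(f_\alpha u)\chi(vf_\beta^*)
\]
for both signs. Hence $\sum a^j_{\alpha\beta}\phi_t(f_\alpha u)\chi(vf_\beta^*)=0$ for all $u$ and $j$. By Lemma \ref{lem:ann}, $\chi(v)=0$.

We have shown that \eqref{eq:v} implies $\chi(v)=0$. So there are $g_0,g\in\cS'^*$ with $\chi(v)=m_s'^+(vg_0)+\phi'_s(vg)$ on $\F$. The second relation in \eqref{eq:chi} gives $\tau(ug_0)=0$ for all $u$, so $g_0=0$. The first gives $g\neq0$. The third, together with Lemma \ref{lem:ann} for $Q$, gives
\[
(P-t)g\in\F(Q-s).
\]
Since $\deg g<\deg Q$, right multiplication by $g$ is a nonzero module map $\F/\F(P-t)\to\F/\F(Q-s)$.

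Every nonzero map between these modules is an isomorphism. Indeed, by (d) both $\F g+\F(Q-s)$ and $\{u:ug\in\F(Q-s)\}$ are principal, and irreducibility forces them to be $\F$ and $\F(P-t)$. An element of $GL_2(\F)$ has constant determinant on matrices of each size, so (d) yields $c\neq0$ with
\[
\det(P(A)-t)=c^k\det(Q(A)-s)\qquad\text{for all }k\text{ and all }A\in M_k(\C)^n.
\]
The top-degree parts of $P$ and $Q$ have nonzero determinant on generic matrices of every large size, by Amitsur's theorem. Comparing them shows that $c$ does not depend on $(t,s)$, and that $c=1$ if $P=Q$. Taking $A=0$ and $k=1$ gives $t=cs+b$, where $b=P(0)-cQ(0)$. If $\nu$ has a singular part, all of this holds for infinitely many real pairs $(t,s)$. Thus $c,b$ are real and $P\sim Q$. This proves the first assertion, as $\F$ is dense.

If $P=Q$, the singular part of $\nu$ lies on the diagonal. The endomorphisms of $\F/\F(P-t)$ form a complex division algebra of countable dimension, which must be $\C$. So $g$ is a scalar, and $\chi_{t,t}$ is a multiple of $\phi_t$. Let $w$ be the singular component of $x$. Then $\tau(wu)=\int\gamma(t)\phi_t(u)\,d\mu(t)$ for some $\gamma\in L^1(\mu)$ and all $u\in\F$. Hence $w=\gamma(P)$.
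\end{proof}

By Bergman's theorem \cite{Ber}, the centralizer in $\F$ of a non-constant polynomial is $\C[P]$ for a non-composite $P$. Part (i) below is its analogue in $M$. We shall use twice that
\begin{equation}\label{eq:kernel}
k_\epsilon(r,r')=\frac\epsilon\pi\int\frac{dt}{|t+i\epsilon-r|\,|t+i\epsilon-r'|}\le1,\qquad\lim_{\epsilon\to0}k_\epsilon(r,r')=0\quad\text{if }r\ne r'.
\end{equation}

\begin{cor}\label{cor:mix}
(i) The commutant of $f(P)$ in $M$ is $W^*(P)$, for every non-constant real polynomial $f$.

(ii) If $P\not\sim Q$ and $a,b\in\F$, then $\epsilon\int\|E_Q(aR(t\pm i\epsilon)b)\|_2^2\,dt\to0$ as $\epsilon\to0$.
\end{cor}
\begin{proof}
For (i), the set $\{f(t)=f(s)\}$ is null. For (ii), write $\tau(e(dr)be'(ds)a)=\nu_s(dr)\mu'(ds)$. The measures $\nu_s$ have no atoms and have variation at most $\|a\|\|b\|$. Moreover $E_Q(aR(z)b)(s)=G_{\nu_s}(z)$. So the quantity in question is at most $\pi\iiint k_\epsilon\,d|\nu_s|\,d|\nu_s|\,d\mu'(s)$, which tends to zero.
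\end{proof}

\section{Loop Equations and the Sine Process.}\label{sec:sine}

Let $\mathcal N$ be the set of functions on $\C\setminus\R$ of the form
\[
s(w)=b-\kappa w+\int\Big(\frac1{w-x}+\frac x{1+x^2}\Big)d\omega(x),
\]
where $b\in\R$, $\kappa\ge0$, and $\omega$ is a sum of unit point masses with $\int(1+x^2)^{-1}d\omega<\infty$. Multiple points are allowed. For locally uniform convergence, the sets $\{|s(w_0)|\le K\}$ are compact and $\omega$ depends continuously on $s$.

A \emph{test function} is a function $F(s)=F_0(s(w_1),\dots,s(w_l))$ with $l\geq1$, $F_0\in C_c^1(\C^l)$ and $\im w_k>0$. Its derivative when each point $x$ moves with velocity $1/(w-x)$ is
\[
\cD_wF=\sum_{w'}\frac{\partial F}{\partial s(w')}\int\frac{d\omega(x)}{(w'-x)^2(w-x)} .
\]
Here $w'$ runs over the $w_k$ and their conjugates, and the partial derivatives are Wirtinger derivatives. The function $\cD_wF$ is bounded and continuous on $\mathcal N$.

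We use the following result \cite[Theorem 1.3]{KM}. Let $(p_k)_{k\in\mathbb Z}$ be strictly increasing, with $p_k/k\to1$ as $k\to\pm\infty$ and $\sum_{p_k\neq0}1/p_k$ convergent in principal value. Resample the points in $[-L,L]$, keeping their number, with density proportional to
\begin{equation}\label{eq:ope}
\prod_{i<k}(x_i-x_k)^2\ \prod_i\ \mathrm{p.v.}\!\!\prod_{|p_k|>L}(1-x_i/p_k)^2 .
\end{equation}
Then the kernel of the resulting determinantal process converges locally uniformly to the sine kernel as $L\to\infty$.

\begin{proposition}\label{prop:unique}
Let $s$ be a random element of $\mathcal N$ with $\liminf_{\eta\to\infty}|s(i\eta)|<\infty$ almost surely. Suppose that
\begin{equation}\label{eq:loop}
\E\big[F(s)(s(w)^2+\pi^2)+\cD_wF(s)\big]=0
\end{equation}
for all test functions $F$ and all non-real $w$. Then $\omega$ is the sine process.
\end{proposition}
\begin{proof}
\emph{Behaviour at infinity.} Take $w=i\eta$ and $F=\psi(s(i\eta))\overline{(s(i\eta)^2+\pi^2)}$, where $0\le\psi\in C_c^1(\C)$. Since $\int|i\eta-x|^{-3}d\omega\le\eta^{-2}|s(i\eta)|$, we have $\cD_wF=O(\eta^{-2})$. Hence almost surely, for every such $\psi$,
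\[
\int_1^\infty\psi(s(i\eta))\,|s(i\eta)^2+\pi^2|^2\,\frac{d\eta}\eta<\infty .
\]
The functions $s(\eta\,\cdot)$ form a normal family on the upper half-plane. By the last bound, their only possible limits as $\eta\to\infty$ are the constants $-i\pi$ and $\infty$. The set of limits is connected and is not $\{\infty\}$, so $s(\eta\,\cdot)\to-i\pi$. Thus $\kappa=0$, and the rescaled measures $\eta^{-1}\omega(\eta\,\cdot)$ converge vaguely to Lebesgue measure. Now write
\[
s(w)-\int_{|x|\le\eta}\frac{d\omega}{w-x}=s(i\eta)-\int_{|x|\le\eta}\frac{d\omega}{i\eta-x}+\int_{|x|>\eta}\Big(\frac1{w-x}-\frac1{i\eta-x}\Big)d\omega .
\]
After rescaling, and using $\omega([-\eta,\eta])=O(\eta)$ for the tail, the last two terms together tend to $-\mathrm{p.v.}\int(i-u)^{-1}du=i\pi$. Therefore $s(w)=\mathrm{p.v.}\int(w-x)^{-1}d\omega$. This verifies the hypotheses of \cite{KM}, except that the points may not be simple.

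\emph{Integration by parts.} For $\varphi\in C_c^\infty(\R)$, take an almost analytic extension $\tilde\varphi$ with $\bar\partial\tilde\varphi=O(|\im w|^3)$, and put $d\nu_\varphi=-\pi^{-1}\bar\partial\tilde\varphi\,dA$. Then $\int(w-x)^{-1}d\nu_\varphi(w)=\varphi(x)$ and $\int s\,d\nu_\varphi=\omega(\varphi)$. Suppose that $\varphi$ is supported in $J=(-L,L)$, where $\pm L$ are almost surely not points of $\omega$. Let $x_1,\dots,x_r$ be the points in $J$, and let $s_{\rm out}(w)=s(w)-\sum_i(w-x_i)^{-1}$. Integrating \eqref{eq:loop} against $\nu_\varphi$ gives
\begin{equation}\label{eq:ibp}
\E\Big[\sum_i\varphi(x_i)\partial_{x_i}F+F\sum_{i,k}\frac{\varphi(x_i)-\varphi(x_k)}{x_i-x_k}+2F\sum_i\varphi(x_i)s_{\rm out}(x_i)\Big]=0,
\end{equation}
where the quotient is read as $\varphi'$ at coincident points.

Approximation by Riemann sums extends \eqref{eq:ibp} to $F=\psi(s(i))F_1$, where $F_1$ is any $C^1$ function of finitely many smooth linear statistics $\omega(\theta)$. A factor depending only on statistics with $\theta'=0$ on the support of $\varphi$ is not differentiated. By the monotone class theorem, we may thus insert any bounded function of $(r,\omega|_{J^c})$. Choose it supported where $r$ and $|s_{\rm out}(i)|$ are bounded. Then $|s(i)|$ is bounded as well, and $\psi$ can be dropped. Let $\gamma$ be the symmetric conditional law of $(x_1,\dots,x_r)$ given $(r,\omega|_{J^c})$. We conclude that almost surely
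\begin{equation}\label{eq:dlr}
\int\Big[\dv v+\sum_{i\ne k}\frac{v_i-v_k}{x_i-x_k}+2\sum_iv_i\,s_{\rm out}(x_i)\Big]d\gamma=0
\end{equation}
for the fields $v_i=F_1\varphi(x_i)$. Every permutation-equivariant polynomial field has the form $v_i=\sum_kF_kx_i^k$, with $F_k$ polynomials in the power sums. Suitable functions of a linear statistic give symmetric cutoffs in $J^r$. Hence \eqref{eq:dlr} holds for all smooth equivariant fields of compact support in $J^r$, by $C^1$ approximation.

\emph{The conditional law.} Take $v_i=F_1\sum_k\epsilon\,\theta((x_i-x_k)/\epsilon)$, where $F_1\geq0$ is a symmetric cutoff, $\theta\in C_c^\infty(\R)$, and $\theta(u)=u$ near zero. As $\epsilon\to0$, the integrand in \eqref{eq:dlr} converges boundedly to $F_1\sum_cr_c(r_c^2-1)$, where the $r_c$ are the multiplicities. So the points are simple. On the chamber $x_1<\dots<x_r$, equation \eqref{eq:dlr} says that $\gamma$ divided by the density \eqref{eq:ope} has zero distributional gradient. Thus $\gamma$ is given by \eqref{eq:ope}. Letting $L\to\infty$ and applying \cite{KM} finishes the proof.
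\end{proof}

\section{Local Statistics.}\label{sec:local}

\subsection{The score.}

Assume that $Y^N\to y$ and $\sup I(Y^N)<\infty$. Multiply $\sqrt{p_N}$ by a Lipschitz cutoff in $\max_j\|Y_j\|$ and renormalize. This changes the law by $o(1)$ in total variation and increases $I$ by at most $o(1)$. So we may assume that the norms $\|Y_j\|$ are uniformly bounded. We write $q$ for $q(Y^N)$, and $\|\cdot\|_p$ for normalized Schatten norms.

The score $\Xi=-N^{-1}\nabla\log p_N$ satisfies $\sum_j\E\|\Xi_j\|_2^2=I(Y^N)$. Let $D_{j,A}$ be the derivative in $Y_j$ in the direction $A$, extended complex linearly in $A$. Let $(e_\kappa)$ be an orthonormal basis of the Hermitian matrices. For a matrix-valued $C^1$ function $V$, integration by parts gives
\begin{equation}\label{eq:score}
\E\tr(\Xi_jV)=\E\dv_jV,\qquad\dv_jV=N^{-2}\sum_\kappa\Tr(e_\kappa D_{j,e_\kappa}V).
\end{equation}
On products of polynomials and resolvents, $\dv_j=(\tr\otimes\tr)\partial_j$. For a scalar function $Z$,
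\[
\dv_j(ZV)=Z\dv_jV+N^{-2}D_{j,V}Z .
\]

Fix a free ultrafilter on $\mathbb N$. Until Section \ref{sec:proof}, all limits in $N$ are taken along it. Let $\cH$ be the Hilbert space ultraproduct of the spaces of random matrices, with $\langle x,x'\rangle=\lim\E\tr(x_Nx_N'^*)$. It is an $\F$-bimodule containing $L^2(M)$. By \eqref{eq:score}, the projections $\xi_j$ of the $\Xi_j$ onto $L^2(M)$ are conjugate variables. So Section \ref{sec:joint} applies, and
\begin{equation}\label{eq:excess}
\|\Xi-\xi\|^2_{\cH^n}=\lim I(Y^N)-\Phi^*(y).
\end{equation}

Let $\mathcal Z$ be the algebra of uniformly bounded sequences of scalar $C^1$ functions $Z_N$ with $|D_{j,A}Z_N|\le CN^{3/2}\|A\|$, both bounds being required on the support of $p_N$. Let $\Pi$ be the projection onto the closed span of the vectors $Zq$, for $Z\in\mathcal Z$ and $q\in\F$. It commutes with both actions of $\F$. Applying \eqref{eq:score} to $Zq$ gives
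\begin{equation}\label{eq:Pi}
\Pi(\Xi_j-\xi_j)=0 .
\end{equation}

Let $P$ be self-adjoint and non-composite. In an eigenbasis of $H=P(Y^N)$, define the seminorm
\[
[A]_P^2=\frac1N\sum_{i,k}\frac{|A_{ik}|^2}{1+N|\lambda_i-\lambda_k|}\le\|A\|_2^2 .
\]
The next lemma is a form of quantum ergodicity.

\begin{lem}\label{lem:qe}
If $(x_N)$ represents $x\in L^2(M)$, then $\lim\E[x_N]_P^2\le\|E_Px\|_2^2$.
\end{lem}
\begin{proof}
Let $0\le g_\delta\le1$ be continuous, equal to $1$ on $[-\delta,\delta]$ and supported in $[-2\delta,2\delta]$. The limit is at most $\langle g_\delta(\operatorname{ad}P)x,x\rangle$. As $\delta\to0$ this tends to $\|E_Px\|_2^2$, by Theorem \ref{thm:joint}.
\end{proof}

\subsection{Microscopic test matrices.}

The following estimate goes back to Clark and Aleksandrov (see \cite{CMR}).

\begin{lem}\label{lem:clark}
Let $\nu$ be a probability measure and $1<p\le2$. On every horizontal line off the real axis, $G_{f\nu}/(1+|G_\nu|)$ has $L^p$ norm at most $C_p\|f\|_{L^p(\nu)}$. The same holds for boundary values.
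\end{lem}
\begin{proof}
Put $G=G_\nu$. The function $b=(G+i)/(G-i)$ has modulus less than one on the upper half-plane. With $r_z(t)=(z-t)^{-1}$ we have
\[
\frac{i\,(1-b(z)\overline{b(w)})}{2\pi(z-\bar w)}=\frac{\langle r_z,r_w\rangle_{L^2(\nu)}}{\pi(G(z)-i)\overline{(G(w)-i)}} .
\]
This kernel is dominated by the Szeg\H{o} kernel. Hence $G_{f\nu}/(G-i)$ has $H^2$ norm at most $\sqrt\pi\|f\|_2$, which is the case $p=2$. Now interpolate with the weak $(1,1)$ inequality for Cauchy transforms. Boundary values are covered by Fatou's lemma.
\end{proof}

Write $G(z)=(z-H)^{-1}$ and $s_{N,t}(w)=\tr G(t+w/N)$. The function $s_{N,t}$ lies in $\mathcal N$, with points $x_i=N(\lambda_i-t)$. Fix a test function $F$ and a non-real $w$. Let $\theta_N$ be deterministic measurable functions, uniformly bounded and supported in a common bounded set. We call
\[
U=\int\theta_N(t)\,F(s_{N,t})\,G(t+w/N)\,dt
\]
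a \emph{test matrix} for $P$. Its adjoint is again a test matrix. Choose $K$ such that $F$ is supported in $\{|s(i)|\le K\}$, and let $\Lambda=\{t:|s_{N,t}(i)|\le K\}$. By compactness, $s_{N,t}(w')$ is bounded on $\Lambda$ for each fixed $w'$.

For constant matrices $A,B$, and with $z=t+w/N$, direct differentiation gives
\begin{multline}\label{eq:div}
\dv_j\big(F\,AG(z)B\big)=\sum a^j_{\alpha\beta}\Big(F\,\tr(G(z)f_\alpha A)\tr(G(z)Bf_\beta^*)
+\sum_{w'}\frac{\partial F}{\partial s(w')}\Sigma_{w'}(f_\alpha A,Bf_\beta^*)\Big),\\
\text{where}\quad\Sigma_{w'}(A,B)=\sum_{i,k}\frac{A_{ik}B_{ki}}{(w'-x_i)^2(w-x_k)} .
\end{multline}
The two kinds of terms satisfy
\begin{equation}\label{eq:two}
\int_\Lambda|\tr(G(z)A)|^2dt\le C[A]_P^2,\qquad\int|\Sigma_{w'}(A,B)|\,dt\le C[A]_P[B]_P .
\end{equation}
The first bound is Lemma \ref{lem:clark} for the empirical measure of $H$. The second follows from the Cauchy--Schwarz inequality, because the convolution of $(1+|x|)^{-2}$ and $(1+|x|)^{-1}$ is $O((1+|x|)^{-1})$.

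\begin{lem}\label{lem:U}
A test matrix satisfies the following deterministic bounds.
\begin{enumerate}
\item[(i)] $\|U\|\le C\log N$, and $\|U\|_q\le C_q$ for $q<\infty$.
\item[(ii)] $|\dv_j(AUB)|\le C\sum_{\alpha,\beta}[f_\alpha A]_P[Bf_\beta^*]_P$ for constant $A,B$.
\item[(iii)] $\tr(Uq)\in\mathcal Z$ for $q\in\F$.
\end{enumerate}
\end{lem}
\begin{proof}
The operator norm bound is immediate. Lemma \ref{lem:clark} gives $|\tr(Ug(H))|\le C_p\|g(H)\|_p$ for $1<p\le2$. Since $U$ is a function of $H$, (i) follows by duality. Part (ii) follows from \eqref{eq:div} and \eqref{eq:two}. On $\Lambda$ we have $\|G(t+w'/N)\|_2^2\le CN$. So, in a direction of operator norm one, the derivatives of $F$ and of $\tr(Gq)$ are $O(N)$, while $\tr(Gq)=O(N^{1/2})$. This proves (iii).
\end{proof}

\subsection{The error in the loop equations.}

Put $m^\pm(t)=m_t^\pm(1)$ and $\sigma(t)=\sum_j\Tr(a^jW(t)a^jW(t))$. By Lemma \ref{lem:ann}, $\sigma>0$ $\mu$-almost everywhere. Call a compact set $S$ \emph{good} if $\rho$, $\sigma$ and $m^\pm$ are continuous on $S$ and $\rho,\sigma>0$ there. By Lusin's theorem, good sets exhaust $\mu$.

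\begin{proposition}\label{prop:loop}
Let $U$ be a test matrix with $\theta_N$ supported in a good set $S$, and let $V_j=\sum a^j_{\alpha\beta}f_\beta^*Uf_\alpha$. Then
\[
\sum_j\langle V_j,\Xi_j-\xi_j\rangle=\lim\int\theta_N(t)\sigma(t)\,\E\,\mathcal E_t(s_{N,t})\,dt,
\]
where $\mathcal E_t(s)=F(s)\,(s(w)-m^+(t))(s(w)-m^-(t))+\cD_wF(s)$.
\end{proposition}
\begin{proof}
In this proof, $L^p$ refers to the measure $\E\int_{S\cap\Lambda}dt$, and $z=t+w/N$. For $x\in L^2(M)$, let $\ell_{t,x}$ be the complex affine function with $\ell_{t,x}(m^\pm(t))=m_t^\pm(x)$. Its slope is $\phi_t(x)$. We claim that
\begin{equation}\label{eq:affine}
\tr(G(z)x_N)-\ell_{t,x}(s_{N,t}(w))\longrightarrow0\quad\text{in }L^2 .
\end{equation}
First let $x_N=p(H)$ for a polynomial $p$ in one variable. Then $\tr(G(z)p(H))-p(z)\tr G(z)$ converges to $-\int\frac{p(t)-p(r)}{t-r}d\mu(r)$, which proves the claim in this case. In general choose $p$ with $\|E_Px-p(P)\|_2<\delta$. Replacing $x_N$ by $p(H)$ changes the first term in \eqref{eq:affine} by $O(\delta)$, by \eqref{eq:two} and Lemma \ref{lem:qe}. It changes the second term by $O(\delta)$, by Lemma \ref{lem:clark} for $\mu$, since $m^\pm$ and $1/\rho$ are bounded on $S$. This proves \eqref{eq:affine}.

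Similarly, for $a,b\in\F$,
\begin{equation}\label{eq:Sigma}
\Sigma_{w'}(a,b)-\phi_t(a)\phi_t(b)\,\Sigma_{w'}(1,1)\longrightarrow0\quad\text{in }L^1 .
\end{equation}
Indeed, \eqref{eq:two} and Lemma \ref{lem:qe} reduce this to $a=p_1(H)$ and $b=p_2(H)$. In that case the difference is $O(N^{-1}\sum_i(1+x_i^2)^{-1})$, which is $O(1/N)$ on $\Lambda$.

Now let $v_j=\sum a^j_{\alpha\beta}f_\beta^*G(z)f_\alpha$. By \eqref{eq:score}, the left side of the asserted identity is the limit of the expectation of
\[
\int\theta_N\sum_j\Big(F\big((\tr\otimes\tr)(\partial_jv_j)-\tr(\xi_{j,N}v_j)\big)+N^{-2}D_{j,v_j}F\Big)dt .
\]
By \eqref{eq:div} and \eqref{eq:Sigma}, the last terms sum to $\sigma\cD_wF$, up to an error tending to zero in $L^1$. By \eqref{eq:affine}, the coefficient of $F$ may be replaced by a quadratic polynomial in $s_{N,t}(w)$ with leading coefficient $\sigma(t)$. The values of this polynomial at $m^\pm(t)$ are the boundary values of $\sum_j((\tau\otimes\tau)(\partial_jv_j)-\tau(\xi_jv_j))$, computed in $M$. They vanish by the conjugate relation. Since $m^+(t)\ne m^-(t)$, this determines the polynomial.
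\end{proof}

Let $\mathcal V_P\subset\cH$ be the closed span of the vectors $(1-\Pi)(aUb)$, where $a,b\in\F$ and $U$ is a test matrix for $P$.

\begin{cor}\label{cor:sine}
If each $\Xi_j-\xi_j$ is orthogonal to $\mathcal V_P$, then $P$ has sine statistics along the ultrafilter.
\end{cor}
\begin{proof}
Suppose not. Then there are a real $\Psi$, a number $\delta>0$, a good set $S$ and sets $S_N\subset S$ with $\lim|S_N|>0$, such that the difference inside the absolute value in \eqref{eq:sine} exceeds $\delta$ on $S_N$. Choose $t$ uniformly in $S_N$, independently of $Y^N$. The weak $(1,1)$ inequality gives $\mathbb P(|s_{N,t}(i\eta)|>K)\le C/K$ for all $K,\eta>0$. So $(t,s_{N,t})$ converges in law to some $(t,\tilde s)$, and $\liminf_{\eta\to\infty}|\tilde s(i\eta)|<\infty$ almost surely.

Apply Proposition \ref{prop:loop} with $\theta_N=\theta1_{S_N}$, where $\theta$ is continuous. Its left side is zero by \eqref{eq:Pi} and the hypothesis. Thus $\E[\mathcal E_t(\tilde s)\mid t]=0$. By separability, this holds almost surely for all $F$ and $w$ at once. Given $t$, the function
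\[
s(w)=\rho(t)^{-1}\big(\tilde s(w/\rho(t))-\operatorname{Re}m^+(t)\big)
\]
therefore satisfies \eqref{eq:loop}. By Proposition \ref{prop:unique} its points form the sine process. This contradicts the choice of $S_N$.
\end{proof}

\subsection{Orthogonality.}

\begin{proposition}\label{prop:orth}
If $P,Q$ are self-adjoint and non-composite and $P\not\sim Q$, then $\mathcal V_P\perp\mathcal V_Q$.
\end{proposition}
\begin{proof}
Let $\mathbf E$ be the projection of $\cH$ onto the vectors which commute with $P$. It fixes every test matrix for $P$. Since $\Pi$ is a bimodule map, it suffices to prove that $\mathbf E$ vanishes on $\mathcal V_Q$.

Let $\mathcal X$ be the linear span of the sequences $aU'b$ and $Zq$, where $U'$ is a test matrix for $Q$, $a,b,q\in\F$ and $Z\in\mathcal Z$. Its closure contains $\mathcal V_Q$. Let $x\in\mathcal X$, and let $e$ be the spectral measure of left multiplication by $P$ on $\cH$. By Lemma \ref{lem:U}(i), $|\langle g(P)x,x\rangle|\le C\|g\|_{L^2(\mu)}$ for continuous $g$. Since $\mathbf E$ commutes with $e$, it follows that
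\[
\langle e(dt)\mathbf Ex,f_\beta x\rangle=\kappa^x_\beta(t)\,dt,
\]
where $\kappa_\beta^x\in L^1(\R)$ vanishes on $\{\rho=0\}$. The map $x\mapsto\kappa_\beta^x$ extends continuously to the closure of $\mathcal X$.

Fix $j$ and $u\in\F$. Let $S$ be a bounded set on which $m_{t\pm i\epsilon}(1)$ and $m_{t\pm i\epsilon}(f_\alpha u)$ are bounded uniformly in $\epsilon$. Such sets exhaust $\R$ up to a null set. Let $|\vartheta|\le1_S$. We will show that
\begin{equation}\label{eq:goal}
\Big|\int\vartheta\rho\sum a^j_{\alpha\beta}\,\phi_t(f_\alpha u)\,\kappa_\beta^x\,dt\Big|\le C\|x\|_\cH\|\Pi x\|_\cH,
\end{equation}
with $C$ independent of $x\in\mathcal X$. This suffices. Indeed, \eqref{eq:goal} then holds for $x\in\mathcal V_Q$, where $\Pi x=0$. Lemma \ref{lem:ann} gives $\kappa_1^x=0$, and $\|\mathbf Ex\|^2=\int\kappa_1^x=0$.

Put $z=t\pm i\epsilon$ and $T=G(z)xG(\bar z)$, and apply \eqref{eq:score} to $V=uTx^*$. Expanding by the Leibniz rule, we get
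\begin{equation}\label{eq:J}
\E J_0(T)=\E(J_1+J_2+J_3).
\end{equation}
Here $J_0(T)$ is $\tr(\Xi_juTx^*)$ minus the terms in which $u$ or the final factor $x^*$ is differentiated. The two resolvents contribute
\[
J_1=\sum a^j_{\alpha\beta}\tr(G(z)f_\alpha u)\tr(Tx^*f_\beta^*),\qquad
J_2=\sum a^j_{\alpha\beta}\tr(Tf_\alpha u)\tr(G(\bar z)x^*f_\beta^*).
\]
Finally $J_3=\dv_j(AxB)$, where $A=uG(z)$ and $B=G(\bar z)x^*$ are held constant. We integrate \eqref{eq:J} against $\pi^{-1}\epsilon\,\vartheta(t)dt$ and subtract the results for the two signs. We let $N\to\infty$ first and then $\epsilon\to0$. For fixed $\epsilon$ the integrands are equicontinuous in $t$, so the limit in $N$ commutes with the integral. Terms in which a factor $Z\in\mathcal Z$ is differentiated are $O(N^{-1/2}\log N)$ and can be dropped.

\emph{The term $J_0$.} This is a random linear functional which does not depend on $z$. By Lemma \ref{lem:U}(i),(ii) and H\"older's inequality, $|J_0(T)|\le C_x(1+\|\Xi_j\|_2)\|T\|_4$. Let
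\[
\Upsilon^\pm x=\frac\epsilon\pi\int\vartheta(t)\,G(t\pm i\epsilon)\,x\,G(t\mp i\epsilon)\,dt .
\]
Since $\pi^{-1}\epsilon\int|G(t+i\epsilon)|^2dt=1$, these maps are contractions in every Schatten norm. Their difference is a function of left and right multiplication by $P$. This function vanishes on the diagonal and is bounded by $2k_\epsilon$. By \eqref{eq:kernel}, $(\Upsilon^+-\Upsilon^-)x\to0$ in $\cH$. As $\|x\|_8$ is bounded, the convergence also holds for the norm $\lim(\E\|\cdot\|_4^4)^{1/4}$. So $J_0$ contributes nothing.

\emph{The term $J_1$.} Its first factor converges boundedly in probability to $m_z(f_\alpha u)$. By \eqref{eq:kernel}, the off-diagonal part of the joint spectral measure contributes $o(1)$ to $\pi^{-1}\epsilon\langle T,f_\beta x\rangle$ in $L^1(dt)$. The diagonal part contributes the Poisson integral of $\kappa_\beta^x$. Thus $J_1$ contributes $-2\pi i$ times the integral in \eqref{eq:goal}.

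\emph{The term $J_2$.} We have $\epsilon|\tr(Tf_\alpha u)|\le C\epsilon\|G(z)x\|_2\|G(\bar z)\|_2$. Here $\epsilon\|G(\bar z)\|_2^2\to|\im m_z(1)|$, which is bounded on $S$, and $\epsilon\int\|G(z)x\|_2^2dt=\pi\|x\|_2^2$. So $\epsilon\tr(Tf_\alpha u)$ has limiting norm at most $C\|x\|_\cH$ in $L^2(\E\int_Sdt)$.

The other factor is the conjugate of $\tr(G(z)f_\beta x)$. Let $p_k$ be the orthonormal polynomials of $\mu$, and put $Z_k=\tr(p_k(H)f_\beta x)$. By Lemma \ref{lem:U}(iii), $Z_k\in\mathcal Z$. The vectors $Z_kp_k(H)$ are orthogonal, lie in the range of $\Pi$, and satisfy
\[
\|Z_kp_k(H)\|_\cH^2=\lim\E|Z_k|^2=\langle f_\beta x,Z_kp_k(H)\rangle .
\]
Hence $\sum_k\lim\E|Z_k|^2\le C\|\Pi x\|_\cH^2$. Expand $(z-\cdot)^{-1}$ in $L^2(\mu)$. This shows that $\tr(G(z)f_\beta x)$ is approximated in limiting mean square by $G_{g\mu}(z)$, where $g=\sum_{k\le k_0}Z_kp_k$ and $k_0\to\infty$. By Lemma \ref{lem:clark}, its limiting norm in $L^2(\E\int_Sdt)$ is at most $C\|\Pi x\|_\cH$. So $J_2$ contributes at most the right side of \eqref{eq:goal}.

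\emph{The term $J_3$.} When a factor $U'$ is differentiated, we use Lemma \ref{lem:U}(ii) for $Q$. When a polynomial factor is differentiated, we use $|\tr A'|\le[A']_Q$ and $|\tr(A'U')|\le[A']_Q\|U'\|_2$. In every case we obtain finitely many $a',b'\in\F$ such that
\[
|J_3|\le C_x\sum_{a',b'}[a'G(z)b']_Q\,\|G(\bar z)x^*\|_2+o(1).
\]
By the Cauchy--Schwarz inequality and Lemma \ref{lem:qe} for $Q$, the contribution of $J_3$ is at most
\[
C_x\sum_{a',b'}\Big(\epsilon\int\|E_Q(a'R(z)b')\|_2^2\,dt\Big)^{1/2}.
\]
This tends to zero by Corollary \ref{cor:mix}(ii), and \eqref{eq:goal} follows.
\end{proof}

\subsection{The exceptional set.}\label{sec:proof}

\begin{thm}\label{thm:main}
Suppose that $Y^N\to y$ and $\sup_NI(Y^N)<\infty$. Every subsequence has a further subsequence along which all non-composite self-adjoint polynomials, outside countably many isospectral classes, have sine statistics. If $I(Y^N)\to\Phi^*(y)$, then all of them have sine statistics along the full sequence.
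\end{thm}
\begin{proof}
If $I(Y^N)\to\Phi^*(y)$, then $\Xi=\xi$ for every ultrafilter by \eqref{eq:excess}, and Corollary \ref{cor:sine} applies to every $P$.

In general, a vector has nonzero projection on at most countably many members of an orthogonal family of subspaces. By Corollary \ref{cor:sine} and Proposition \ref{prop:orth}, only countably many classes are exceptional along any one ultrafilter.

Suppose that the first assertion fails for some infinite set of indices. Then every infinite subset of it has uncountably many exceptional classes. By recursion over the countable ordinals $\iota$, choose pairwise inequivalent $P_\iota$ and infinite subsets $A_\iota$ with two properties. First, $A_\iota\setminus A_{\iota'}$ is finite for $\iota'<\iota$. Second, for some $\Psi$ the left side of \eqref{eq:sine} for $P_\iota$ is bounded away from zero on $A_\iota$. Each step is possible, because a diagonal argument gives an infinite set almost contained in the countably many earlier ones. Some free ultrafilter contains all the sets $A_\iota$. It has uncountably many exceptional classes, which is a contradiction.
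\end{proof}

\begin{cor}
Suppose that $Y^N\to y$, $\sup_NI(Y^N)<\infty$ and $n\ge2$. The left side of \eqref{eq:sine} tends to zero in probability when $P$ has an absolutely continuous law on the self-adjoint polynomials of degree at most $d$.
\end{cor}
\begin{proof}
By the subsequence criterion for convergence in probability, it suffices to see that the composite polynomials and each isospectral class are null sets. The top-degree part of a composite polynomial is a proper power. Proper powers form a Zariski closed cone which does not contain $X_1^d+X_2^d$. Next, let $A=(\operatorname{diag}(0,1,2),\operatorname{diag}(0,1,3),0,\dots,0)$, and let $c_k(P)$ be the centered moments of $P(A)$. An isospectral class lies in $\{c_2=0\}$ or in a level set of $c_3^2/c_2^3$. This rational function is not constant, as it differs at $X_1$ and $X_2$.
\end{proof}

Exceptions do occur. Let $Y_1$ have density proportional to $\prod_{i<k}(\lambda_i-\lambda_k)^2e^{-N\Tr Y_1^2}$ on the Hermitian matrices, and let $Y_2,\dots,Y_n$ be independent GUE matrices. The eigenvalues of $Y_1$ then have the law of the Gaussian symplectic ensemble, so $P=X_1$ does not have sine statistics. Put $h_i=\sum_{k\ne i}(\lambda_i-\lambda_k)^{-1}$. The score of $Y_1$ has eigenvalues $2\lambda_i-2h_i/N$. Since $\sum_ih_i^2=-\sum_i\partial_{\lambda_i}h_i$, integration by parts in the eigenvalues gives $3\,\E\sum_ih_i^2=N^2(N-1)$. Hence $I(Y^N)$ is bounded.

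\subsection{Further questions.}

Our argument gives no rate, and we do not know how fast $I(Y^N)$ may be allowed to grow. It is also natural to ask whether a lower bound on the normalized classical entropy already gives sine statistics for almost every polynomial. The corresponding macroscopic question from \cite{CS}, whether $\chi^*(y)>-\infty$ implies $\chi^*(P(y))>-\infty$, is not addressed here.

\end{document}
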